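\documentclass[a4paper,article,leqno,10pt]{memoir}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{maintheorem}{\ref{thm:main}. Theorem}
\newtheorem*{introcorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand\C{\mathbb{C}}
\newcommand\Gm{\mathbb{G}_{m}}
\newcommand\PP{\mathbb{P}}
\newcommand\sA{\mathscr{A}}
\newcommand\sC{\mathscr{C}}
\newcommand\sD{\mathscr{D}}
\newcommand\sF{\mathscr{F}}
\newcommand\sK{\mathscr{K}}
\newcommand\sO{\mathscr{O}}
\newcommand\sS{\mathscr{S}}
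\newcommand\sV{\mathscr{V}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fu{\mathfrak{u}}
\newcommand\bG{\mathbf{G}}
\newcommand\HH{\mathrm{H}}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Coh{Coh}
\DeclareMathOperator\Perv{Perv}
\DeclareMathOperator\IC{IC}
\DeclareMathOperator\Bun{Bun}
\DeclareMathOperator\Higgs{Higgs}

\title{Perverse sheaves as coherent sheaves on loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let an affine algebraic group $G$ act on a smooth quasi-projective complex variety $X$. Call a coherent complex on the derived Hamiltonian reduction of $T^*X$ small if its weights at fixed points stay within the range of the weights of the algebra $\Omega_X$ of differential forms. We prove that the associated graded of every equivariant mixed Hodge module is small. When there are finitely many orbits and each satisfies a contraction condition, we prove that the category of small complexes is equivalent to the constructible equivariant derived category of $X$, and that small sheaves correspond to perverse sheaves. This realizes Harish-Chandra modules as coherent sheaves, characterizes the Hodge filtration by weight inequalities, and gives the Dolbeault Langlands equivalence on the projective line for every semisimple group.
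\end{abstract}

\chapter{Introduction}

Let $X$ be a smooth quasi-projective variety over $\C$ with an action of an affine algebraic group $G$, and let $\mu\colon T^*X\to\fg^*$ be the moment map. For affine $X$, Arkhipov and Ørsted (2020) used Koszul duality to compare two categories. One consists of the sheaves on the loop space $LX=(X,\Omega_X)$ that are equivariant under $LG=(G,\Omega_G)$. The other consists of the sheaves on the derived Hamiltonian reduction of $T^*X$, studied by Arkhipov and Kanstrup (2015). Both serve as coherent substitutes for equivariant $D$-modules. We show that, in the basic situations of representation theory, the coherent category contains the category of $D$-modules itself, and we determine the image.

The known relation between the two is a deformation. One quantizes the Hamiltonian reduction or, on the Koszul dual side, imposes equivariance for loop rotation (Ben-Zvi and Nadler 2012; Chen 2023). The undeformed category is much larger than the deformed one. If $X$ is a point, it contains every representation of $G$, whereas equivariant $D$-modules are representations of $\pi_0(G)$.

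The excess can be removed by a condition on weights. Let $\lambda$ be a cocharacter of $G$ fixing a point $(x,\xi)\in T^*X$. We require the weights of $\lambda$ on the derived fibre of a complex at $(x,\xi)$ to lie between the least and the greatest weight of $\Lambda^\bullet T_x^*X$, and we call such complexes \emph{small}. This is a window condition of the kind introduced by Špenko and Van den Bergh (2017) and Halpern-Leistner and Sam (2020). Up to a twist by a line bundle, the small complexes form the \emph{limit category} of Pădurariu and Toda (2025), who proposed it as the classical limit of $D$-modules on a stack. Our first result, Theorem~\ref{thm:hodge-small}, holds for every action: \emph{the associated graded of an equivariant mixed Hodge module is small.}

Call an orbit \emph{contractive} if some cocharacter of the stabilizer has positive weights on the Lie algebra of its unipotent radical and negative weights on the normal space. This holds for the orbits of Borel subgroups and of symmetric subgroups on flag varieties, for graded Lie algebras, and for bundles on $\PP^1$. Our main result is that for such actions the classical limit is equivalent to the category it is a limit of.

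\begin{maintheorem}
Suppose that $G$ has finitely many orbits on $X$, all of them contractive. Then the constructible equivariant derived category $D^b_G(X)$ is equivalent to the category of small coherent complexes on the derived Hamiltonian reduction of $T^*X$. The equivalence takes a simple perverse sheaf to the associated graded of its Hodge filtration, and restricts to an equivalence of abelian categories
\[
\Perv_G(X)\;\cong\;\{\text{small objects of }\Coh^G(\mu^{-1}(0))\}.
\]
\end{maintheorem}

The proof has three steps. We identify the two extreme weight spaces of the associated graded of a Hodge module with its stalk and its costalk. We then show that morphisms between small complexes, with support on an orbit, depend only on these extreme weight spaces. It follows that the intersection cohomology modules generate the small category, and that the deformation to $D$-modules is flat on it. Finally, purity forces this deformation to be trivial.

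Two special cases are worth stating. Let $\bG$ be a connected semisimple group with Borel subgroup $B$ and Langlands dual group $\bG^\vee$.

\begin{introcorollary}
Let $K\subset\bG$ be a symmetric subgroup. The category of Harish-Chandra modules of finite length with trivial infinitesimal character is equivalent to the category of small $K$-equivariant coherent sheaves on $\mu^{-1}(0)\subset T^*(\bG/B)$. Up to a shift, the Hodge filtration of a simple $K$-equivariant $D$-module on $\bG/B$ is its only $K$-stable good filtration with small associated graded.
\end{introcorollary}

\begin{introcorollary}
Coherent complexes on the derived stack of semistable $\bG^\vee$-Higgs bundles on $\PP^1$ are equivalent to small complexes on the stack of all $\bG$-Higgs bundles on $\PP^1$ that are $!$-extended from a quasi-compact part.
\end{introcorollary}

The first statement extends to all regular rational infinitesimal characters. The filtration it characterizes is the one that governs unitarity in the work of Davis and Vilonen (2023). The second is the equivalence predicted in genus zero by the Dolbeault geometric Langlands conjecture of Donagi and Pantev (2012), in the form given to it by Pădurariu and Toda (2025). In higher genus, Toda (2026a,b) has proved that conjecture in type~A over parts of the Hitchin base.

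Several earlier results are close to ours. Tanisaki (1987) compared Hodge modules with coherent sheaves on the Steinberg variety at the level of Grothendieck groups. For $B$ acting on $\bG/B$, a coherent realization of the finite Hecke category follows by Langlands duality from Bezrukavnikov (2016). For Langlands parameters, Ben-Zvi, Chen, Helm and Nadler (2023) compare the coherent and constructible Springer sheaves. For constant sheaves, the flatness statement is the equivariant Hodge--de Rham degeneration of Teleman (2000) and Halpern-Leistner and Pomerleano (2020). Our weight estimates on local cohomology follow Teleman (2000) and Halpern-Leistner (2015). Semiorthogonal decompositions of limit categories are constructed by Pădurariu and Toda (2025) and Toda (2026c).

We prove equivalences of dg-categories. We do not address their compatibility with convolution or with Hecke operators.

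\chapter{Derived categories and filtered $D$-modules}

In this chapter we introduce the categories to be compared and the deformation that joins them. All $D$-modules are right modules. Fibres, tensor products and direct images are derived. A coordinate $z$ and its differential $dz$ have the same weight.

\section{Small complexes}

The derived zero fibre of the moment map is the spectrum of
\[
\sA=\Sym_{\sO_X}(\fg\otimes\sO_X[1]\to T_X).
\]
Let $\sC=\sC(X/G)$ be the derived dg-category of $G$-equivariant quasi-coherent dg-modules over $\sA$ whose total cohomology is coherent over $\Sym T_X$. The heart of its standard t-structure is $\Coh^G(\mu^{-1}(0))$, where $\mu^{-1}(0)$ is the scheme-theoretic fibre. Placing $\fg$ and $T_X$ in internal degree $1$ gives a graded version $\sC^{\gr}$.

For $\sF\in\sC$ put
\[
\kappa(\sF)=\sF\otimes_{\Sym T_X}\sO_X .
\]
This is the complex of $\sO_X$-modules underlying the Koszul dual of $\sF$, an $LG$-equivariant sheaf on $LX$ (Mirković and Riche 2010; Arkhipov and Ørsted 2020; Chen 2023). If $\sF=\gr M$ for a filtered $D$-module $M$, it is the associated graded of the de Rham complex of $M$. In particular $\kappa(\gr\omega_X)$ is $\Omega_X$, up to regrading.

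Let $\lambda\colon\Gm\to G$ fix $x\in X$. Write $-a_x$ for the sum of the negative weights of $\lambda$ on $T_x^*X$ and $b_x$ for the sum of the positive ones. These are the extreme weights of $\Lambda^\bullet T^*_xX$. We call $\sF\in\sC$ \textbf{small} if, for every $\lambda$ and every $\lambda$-fixed point $(x,\xi)\in T^*X$, the cohomology of the fibre of $\sF$ at $(x,\xi)$ has weights in $[-a_x,b_x]$. Here $\sF$ is regarded as a complex on the smooth variety $T^*X$.

Small objects form thick subcategories $\sS\subset\sC$ and $\sS^{\gr}\subset\sC^{\gr}$. The fibre of $\sF$ at $(x,0)$ is the fibre of $\kappa(\sF)$ at $x$. For graded $\sF$, semicontinuity shows that it suffices to test $\xi=0$. So smallness is then a condition on the sheaf $\kappa(\sF)$ on the loop space.

\begin{example}
Let $\Gm$ act on $\mathbb{A}^1$, with coordinate $z$ of weight $1$. Then $\mu^{-1}(0)=\{z\xi=0\}$, and the interval at the origin is $[0,1]$. The following cyclic modules are small: $\C[z]$ generated in weight $1$, $\C[\xi]$ generated in weight $0$, and $\C[z,\xi]/(z\xi)$ generated in weight $0$ or in weight $1$. They match the four indecomposable equivariant perverse sheaves on the line.
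\end{example}

\section{The Rees deformation}

Let $D_\hbar=\bigoplus_kF_kD_X\,\hbar^k$. Consider complexes of graded, weakly $G$-equivariant $D_\hbar$-modules equipped with anticommuting $D_\hbar$-linear operators $\iota_a$ of degree $-1$ and internal degree $1$. These depend linearly and equivariantly on $a\in\fg$. The commutator $[d,\iota_a]$ is required to be the difference of the two actions of $\hbar a$, one through $D_\hbar$ and one through the derivative of the group action. Let $\sD_\hbar$ be the derived dg-category of such complexes with coherent total cohomology, and let $\langle k\rangle$ be the internal shift. This category is the homotopy limit of the derived categories of filtered $D$-modules on the nerve $G^\bullet\times X$, so it depends only on the stack $X/G$ (see Chen 2023).

An equivariant $D$-module with a $G$-stable good filtration gives an object of $\sD_\hbar$. Setting $\hbar=0$ gives a functor $\gr\colon\sD_\hbar\to\sC^{\gr}$. Setting $\hbar=1$ gives a functor to the equivariant derived category of $D$-modules (Bernstein and Lunts 1995), whose Ext groups we denote by $\Ext_G$. For $M,M'\in\sD_\hbar$ consider the graded $\C[\hbar]$-modules
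\[
R^i(M,M')=\bigoplus_k\Hom_{\sD_\hbar}(M,M'\langle k\rangle[i]).
\]

\begin{lemma}\label{lem:rees}
The grading of $R^i=R^i(M,M')$ is bounded below, we have $R^i/(\hbar-1)=\Ext^i_G(M,M')$, and there are exact sequences
\[
0\to R^i/\hbar\to\Ext^i_\sC(\gr M,\gr M')\to\ker(\hbar\colon R^{i+1}\to R^{i+1})\to0 .
\]
If the middle terms are finite-dimensional, then $\dim\Ext^i_\sC\ge\dim\Ext^i_G$. Equality holds for all $i$ if and only if all $R^i$ are free.
\end{lemma}

\begin{proof}
The object $M$ has a bounded above resolution by objects induced from equivariant vector bundles, finitely many in each degree. Hence the grading of $R^i$ is bounded below. For the same reason, $\Hom(M,-)$ commutes with filtered colimits that are uniformly bounded below. Apply this functor to $\varinjlim_kM'\langle k\rangle$ and to the cone of $\hbar$ on $M'$. This gives the two formulas. If the middle terms are finite-dimensional, each $R^i$ is finitely generated by the graded Nakayama lemma, and the remaining claims follow.
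\end{proof}

The images of the graded pieces of $R^i$ form the \textbf{Rees filtration} of $\Ext_G^i(M,M')$.

We use the equivariant derived category of algebraic mixed Hodge modules, with its six operations and weights (Saito 1990; Tubach 2025). It is also a homotopy limit over $G^\bullet\times X$. Passing to the underlying filtered $D$-module is exact and commutes with smooth pullback, so it defines a functor to $\sD_\hbar$. For complexes of Hodge modules, the groups $\Ext^i_G$ carry mixed Hodge structures compatible with composition. The step $F^p$ of the Hodge filtration corresponds to internal degree $-p$.

\begin{lemma}\label{lem:containment}
For complexes $M,M'$ of equivariant mixed Hodge modules, the Hodge filtration of $\Ext^i_G(M,M')$ is contained in the Rees filtration.
\end{lemma}

\begin{proof}
Put $V=\Ext^i_G(M,M')$. Mixed Hodge structures form a hereditary category, so $V[-i]$ is a summand of the complex of Hodge structures computing $\Ext_G^\bullet(M,M')$. By adjunction, the evaluation $V\otimes M\to M'[i]$ lifts to a morphism of complexes of Hodge modules, and hence to $\sD_\hbar$. Restrict this lift to the line spanned by a given element of $F^pV$.
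\end{proof}

\section{A formality lemma}

The next lemma is a filtered version of the principle that purity implies formality (Deligne, Griffiths, Morgan and Sullivan 1975). The obstruction argument is in the style of Kaledin (2007).

\begin{lemma}\label{lem:formal}
Let $\mathfrak{E}$ be an internally graded, flat dg-algebra over $\C[\hbar]$, with specializations $\mathfrak{E}_0$ and $\mathfrak{E}_1$. Suppose that its cohomology is the Rees module of a filtered graded algebra $(E,F)$ with each $E^i$ finite-dimensional. Suppose also that $\mathfrak{E}_1$ is quasi-isomorphic to the complexification of a real dg-algebra, and that $F$ makes $E^i$ a pure Hodge structure of weight $i$.
\begin{enumerate}[(i)]
\item Both $\mathfrak{E}_0$ and $\mathfrak{E}_1$ are quasi-isomorphic to $E$, where $\gr_FE$ is identified with $E$ by the Hodge decomposition.
\item If $E$ has only Hodge types $(p,p)$, there are quasi-isomorphisms $\mathfrak{E}_0\leftarrow\mathfrak{E}^\tau\to\mathfrak{E}_1$ that are functorial in $\mathfrak{E}$.
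\end{enumerate}
\end{lemma}

\begin{proof}
The cohomology of $\mathfrak{E}$ is free over $\C[\hbar]$. Homotopy transfer therefore gives a minimal $A_\infty$-structure $m=m_2+m_3+\cdots$ on $E$ that preserves $F$. It is a model of $\mathfrak{E}_1$, and its associated graded is a model of $\mathfrak{E}_0$. The product $m_2$ is real and preserves $F$, so it respects the Hodge decomposition. The conjugate structure $\overline m$ is another minimal model of $\mathfrak{E}_1$. Hence $\overline m=\exp(\operatorname{ad}\eta)\,m$ for some $\eta=\eta_2+\eta_3+\cdots$, where $\eta_j$ is a Hochschild cochain of arity $j$.

Let $n\ge3$ and suppose that $m_j=0$ for $2<j<n$. Comparing arities gives successively $[\eta_j,m_2]=0$ for $j<n-1$, and then
\[
\overline m_n-m_n=[\eta_{n-1},m_2].
\]
Decompose both sides into components of Hodge type $(p,q)$, where $p+q=2-n<0$. The components of $m_n$ have $p\ge0$. Those of $\overline m_n$ have $q\ge0$, hence $p<0$. So $m_n=-[\eta',m_2]$, where $\eta'$ is the part of $\eta_{n-1}$ with $p\ge0$. The transformation $\exp(\operatorname{ad}\eta')$ preserves $F$, kills $m_n$ and leaves lower arities unchanged. The composite of these transformations over all $n$ converges in each arity. It is a filtered isomorphism from $m$ to $m_2$, which proves (i).

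In case (ii), the part of $\mathfrak{E}$ of internal degree $-p$ has no cohomology below degree $2p$, and has cohomology $E^{2p}$ in that degree. Let $\mathfrak{E}^\tau$ be the sum of the truncations $\tau^{\le2p}$ of these parts. It is a dg-subalgebra, and it maps quasi-isomorphically to both specializations.
\end{proof}

\chapter{Weights of Hodge modules}

This chapter concerns a single cocharacter, so varieties carry an action of $\Gm$. We call a bounded equivariant coherent complex $\sK$ of $\sO_X$-modules small if its fibre $\sK_x$ has weights in $[-a_x,b_x]$ at every fixed point.

\section{General lemmata on weights}

The first lemma is the estimate behind the quantization theorem of Teleman (2000). The second is a case of the functoriality of limit categories (Pădurariu and Toda 2025). We include the short proofs.

\begin{lemma}\label{lem:bb}
Let $S$ be a vector space, possibly zero, whose coordinates have positive weights. Let $Y$ be smooth and equivariantly projective over $S$, and let $\sK$ be a bounded equivariant coherent complex on $Y$. If $\sK_y$ has weights $\ge w-a_y$ at every fixed point $y$, then $\mathrm{R}\Gamma(Y,\sK)$ has weights $\ge w$.
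\end{lemma}

\begin{proof}
Filter $\mathrm{R}\Gamma(Y,\sK)$ by supports in the Białynicki-Birula strata. A stratum is an affine bundle over a component $Z$ of the fixed locus, and its fibre coordinates have positive weights. The restriction $\mathscr{N}$ of its normal bundle to $Z$ has positive weights with sum $a_y$, for $y\in Z$. The local cohomology along the stratum is filtered by shifts of the complexes
\[
\mathrm{R}\Gamma\bigl(Z,\sK|_Z\otimes\det\mathscr{N}\otimes\Sym^k\mathscr{N}\otimes\Sym^l(\text{fibre coordinates})\bigr).
\]
Only finitely many of them contribute to each weight, and all have weights $\ge w$.
\end{proof}

\begin{lemma}\label{lem:push}
Direct image along an equivariant projective morphism of smooth quasi-projective varieties preserves small complexes.
\end{lemma}

\begin{proof}
For a closed embedding $i$, the fibre of $i_*\sK$ at $y$ is filtered by the tensor products of $\sK_y$ with the exterior powers of the conormal space, and the claim follows. It remains to treat a projection $X\times\PP^n\to X$. The fibre of the direct image at $x$ is $\mathrm{R}\Gamma(\PP^n,\sK|_{x\times\PP^n})$, and $\sK_{(x,y)}$ has weights $\ge-a_x-a_y$. Lemma~\ref{lem:bb} gives the lower bound. Inverting the action gives the upper bound.
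\end{proof}

\section{Hodge modules are small}

We need three facts from Saito's theory. First, morphisms of mixed Hodge modules are strict for $F$. Second, the direct image $f_+M$ along a projective morphism is a strict complex, and $\kappa(\gr f_+M)=f_*\kappa(\gr M)$ (Saito 1988, 2.3.7; Saito 1990, 2.14).

For the third, let $j$ be the inclusion of the complement of a simple normal crossings divisor $\Delta\subset Y$. Let $\sV$ be an admissible variation of mixed Hodge structure on that complement. Let $\sV^{\ge0}$ and $\sV^{>0}$ be its Deligne extensions whose residues have eigenvalues in $[0,1)$ and in $(0,1]$. Then, by Saito (1990, 3.11),
\begin{equation}\label{eq:log}
\begin{aligned}
\kappa(\gr j_*\sV)&\cong\gr_F\bigl(\Omega_Y^\bullet(\log\Delta)\otimes\sV^{\ge0}\bigr)[\dim Y],\\
\kappa(\gr j_!\sV)&\cong\gr_F\bigl(\Omega_Y^\bullet(\log\Delta)\otimes\sV^{>0}\bigr)[\dim Y],
\end{aligned}
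\end{equation}
and the terms on the right are vector bundles. All these isomorphisms are natural, hence equivariant.

Suppose that the data are equivariant, and let $y$ be a fixed point. Choose local coordinates $z_1,\dots,z_n$ at $y$, of weights $w_1,\dots,w_n$, with $\Delta=\{z_1\cdots z_r=0\}$. The Lie algebra of $\Gm$ acts on $\sV$ by the covariant derivative along $\sum w_iz_i\partial_i$. On the fibre of a Deligne extension at $y$, this operator is $\sum_{i\le r}w_i\operatorname{Res}_i$, and the residues commute. The forms $dz_i/z_i$ have weight $0$. So every weight of the fibre of \eqref{eq:log} at $y$ has the form
\begin{equation}\label{eq:weights}
\sum_{i\le r}\alpha_iw_i+\sum_{i\in J}w_i,\qquad J\subset\{r+1,\dots,n\},
\end{equation}
with $\alpha_i\in[0,1)$ for $j_*$ and $\alpha_i\in(0,1]$ for $j_!$.

\begin{theorem}\label{thm:hodge-small}
Let an affine algebraic group $G$ act on a smooth quasi-projective variety $X$. For every $G$-equivariant mixed Hodge module $M$, the sheaf $\gr M$ is small.
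\end{theorem}

\begin{proof}
We may take $G=\Gm$, and we must show that $\kappa(\gr M)$ is small. We use induction on the dimension of the support $Z$. Choose a smooth, dense, invariant open set $Z^\circ\subset Z$ on which $M$ is a variation $\sV$. Choose an equivariant projective resolution $f\colon Y\to Z$ that is an isomorphism over $Z^\circ$ and for which $\Delta=Y\setminus Z^\circ$ has simple normal crossings.

The numbers \eqref{eq:weights} lie in $[-a_y,b_y]$, so $\gr j_*\sV$ is small. By Lemma~\ref{lem:push}, so is $\gr f_+j_*\sV$. The cohomology modules of $f_+j_*\sV$ in nonzero degrees are supported on $Z\setminus Z^\circ$. So are the kernel and cokernel of the adjunction map $M\to\HH^0f_+j_*\sV$. All of these are equivariant mixed Hodge modules, so their associated gradeds are small by induction. Strictness now shows that $\gr M$ is small.
\end{proof}

\section{Extreme weights and stalks}

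\begin{proposition}\label{prop:stalk}
Let $S$ be a representation of dimension $c$ of a reductive group $L$. Suppose that a central cocharacter of $L$ has positive weights on the coordinates of $S$. Let $i$ be the inclusion of the origin, let $M$ be an $L$-equivariant mixed Hodge module on $S$, and put $\sK=\kappa(\gr M)$. Then, as bigraded representations of $L$,
\begin{enumerate}[(i)]
\item the weight zero part of $\HH^\bullet(\sK_0)$ is $\gr_F\HH^\bullet(i^*M)$;
\item the weight zero part of $\HH^\bullet(\sK_0)\otimes\det S\,[-c]$ is $\gr_F\HH^\bullet(i^!M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Theta(M)$ be the weight zero part of the global de Rham complex of $M$. It is an $L$-equivariant filtered complex. By Cartan's homotopy formula the other weight spaces are acyclic, so $\Theta(M)$ computes $\HH^\bullet(S,M)$. By Theorem~\ref{thm:hodge-small}, the minimal free resolution of $\sK$ has generators of weights $\ge0$. Hence $\gr\Theta(M)$ computes the weight zero part of $\sK_0$. For (i), we must show that $\Theta(M)$ is strict and that its cohomology is $\HH^\bullet(i^*M)$ with the Hodge filtration.

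Let $z$ be a homogeneous coordinate on $S$, and let $u$ be the inclusion of $\{z\ne0\}$. We claim that $\gr\Theta(M)$ is acyclic whenever $M$ is $\Gm$-equivariant and $M=u_!u^*M$. We use induction on the dimension of the support. Choose $Z^\circ$, $\sV$ and $f\colon Y\to Z$ as in the previous proof, now with $Z^\circ\subset\{z\ne0\}$.

A fixed point $y\in Y$ lies over the origin. Near $y$, the function $z\circ f$ is a unit times a monomial in $z_1,\dots,z_r$. It has positive weight, so $w_i>0$ for some $i\le r$. For $j_!\sV$ all the $\alpha_i$ in \eqref{eq:weights} are positive. So all the weights at $y$ are strictly greater than $-a_y$. By Lemma~\ref{lem:bb}, the complex $\mathrm{R}\Gamma(Y,\kappa(\gr j_!\sV))$ has positive weights, and therefore $\gr\Theta(f_+j_!\sV)$ is acyclic.

Consider the cohomology modules of $f_+j_!\sV$ in nonzero degrees, together with the kernel and cokernel of $\HH^0f_+j_!\sV\to M$. They have smaller support. They are again $!$-extensions from $\{z\ne0\}$, because $u_!$ is exact. The claim follows by induction.

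Now let $M$ be arbitrary. Applying the functors $\operatorname{Cone}(u_!u^*\to\mathrm{id})$ for all $c$ coordinates in turn produces a complex $C$ of $\Gm$-equivariant Hodge modules that represents $i_*i^*M$. Its term in degree $0$ is $M$, and its other terms are sums of modules covered by the claim. So $\Theta(M)\to\Theta(C)$ is a filtered quasi-isomorphism. The complex $C$ is strict, with cohomology modules $i_*\HH^m(i^*M)$. For a Hodge structure $V$, the Koszul complex gives a filtered quasi-isomorphism $\Theta(i_*V)\simeq(V,F)$. The canonical truncations of $C$ therefore show that $\Theta(C)$ is strict, with the required cohomology. This proves (i).

The complex $\sK_0\otimes\det S\,[-c]$ is the coherent $!$-restriction of $\sK$ to the origin. It is dual to the fibre of the Serre dual of $\sK$. That Serre dual is $\kappa(\gr\mathbb{D}M)$, where $\mathbb{D}M$ is the dual Hodge module (Saito 1988, 2.4). So (ii) follows from (i) applied to $\mathbb{D}M$.
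\end{proof}

\chapter{Local cohomology along an orbit}

\section{Contractive orbits}

Let $O$ be the orbit of $x\in X$. Write the stabilizer as $H=L\ltimes U$, where $U$ is the unipotent radical and $L$ is reductive, possibly disconnected. Put $N=T_xX/T_xO$ and $c=\dim N$. We call $O$ \textbf{contractive} if some cocharacter $\lambda$ of $H$ has positive weights on $\fu$ and negative weights on $N$. After conjugating $\lambda$ into a maximal torus of $L$ and summing over the Weyl group of $L$, we may assume that $\lambda$ is central in $L$. We do so from now on. Unless stated otherwise, weights are those of $\lambda$.

\begin{example}\label{ex:contractive}
Let $\bG$ be a connected reductive group with Borel subgroup $B$. In each of the following cases all orbits are contractive.
\begin{enumerate}[(i)]
\item For $B$ acting on $\bG/B$, take $\lambda=2\rho^\vee$ at the torus-fixed points.
\item Let $K$ be the fixed subgroup of an involution $\theta$, acting on $\bG/B$. At a Borel subgroup $B'$, choose a $\theta$-stable maximal torus in $B'$ and take $\lambda=2\rho^\vee+\theta(2\rho^\vee)$. The roots occurring in $\fu$ are positive for both $B'$ and $\theta B'$. The space $N$ is a quotient of $\operatorname{Lie}\bG/(\mathfrak{b}'+\theta\mathfrak{b}')$, whose roots are negative for both.
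\item Let a cocharacter $\gamma$ grade $\operatorname{Lie}\bG$, and let its centralizer act on the part of degree $1$. At a point $e$, choose a homogeneous $\mathfrak{sl}_2$-triple $(e,h,f)$ and take $\lambda=h-2\gamma$. The weights of $h$ are positive on $\fu$. They are non-positive on the Slodowy slice, on which $\gamma$ has weight $1$.
\item A quasi-compact open substack of $\Bun_\bG(\PP^1)$ is a quotient $X/G$ with finitely many orbits. At the bundle defined by a dominant cocharacter $\nu$, take $\lambda=\nu$. Here $\fu$ is $\HH^0$ of the part of the adjoint bundle of positive degree, and $N$ is $\HH^1$ of the part of negative degree.
\end{enumerate}
\end{example}

Fix a contractive orbit. Choose $L$-stable decompositions $\fg=\fh\oplus\fm$ and $T_xX=\fm\oplus N$. The fibre of $\sA$ at $x$ is then the tensor product of $\Sym(\fh[1])\otimes\Sym N$, with zero differential, and the Koszul algebra $\Sym(\fm[1]\to\fm)\simeq\C$. For $\sF\in\sC$, the fibre $\sF_x$ over $x\in X$ is a dg-module over $\sA_x$ whose cohomology is finitely generated over $\Sym N$. Put
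\[
\overline\sF=\HH^\bullet(\sF_x\otimes_{\Sym N}\C)\otimes\det\fm .
\]
This is a finite-dimensional graded representation of $L$. Let $\Phi(\sF)$ be the weight zero part of $\overline\sF$. Let $\Psi(\sF)$ be the weight zero part of $\overline\sF\otimes\det N\,[-c]$. Both are cohomological functors of $\sF$.

\begin{lemma}\label{lem:window}
If $\sF$ is small, then $\overline\sF$ has weights $\ge0$ and $\overline\sF\otimes\det N$ has weights $\le0$. The identity component $L^\circ$ acts trivially on $\Phi(\sF)$ and $\Psi(\sF)$.
\end{lemma}

\begin{proof}
The action of $\Sym\fm$ extends to the Koszul algebra. So the fibre of $\sF$ at $(x,0)$ has cohomology
\[
\overline\sF\otimes\det\fm^*\otimes\Lambda^\bullet\fm\;\cong\;\overline\sF\otimes\Lambda^\bullet\fm^*
\]
as a representation of $L$. Extreme weights add in tensor products. Hence, for every cocharacter of $L$, the weights of $\overline\sF$ lie between the extreme weights of $\Lambda^\bullet N^*$. For a cocharacter that is negative on $N$, these extremes are $0$ and the weight of $\det N^*$. This proves the first claim. Applying it to $m\lambda\pm\nu$, with $m\gg0$, shows that any cocharacter $\nu$ of $L$ acts trivially on $\Phi(\sF)$ and $\Psi(\sF)$.
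\end{proof}

There is an $L$-stable locally closed subvariety $S\subset X$ through $x$ that is equivariantly isomorphic to $N$. To construct it, work in an $L$-stable affine neighbourhood of $x$. Cut out an $L$-stable subvariety that is smooth at $x$ with tangent space $N$, and take the set of its points attracted to $x$. The map $G\times S\to X$ is smooth at $(1,x)$, and hence everywhere by contraction. We call $S$ the \textbf{slice}, and write $i\colon\{x\}\to S$.

\begin{lemma}\label{lem:slice}
Let $M$ be a $G$-equivariant mixed Hodge module, and let $M_S$ be its non-characteristic restriction to the slice. Up to a common internal shift depending only on $O$,
\[
\Phi(\gr M)\cong\gr_F\HH^\bullet(i^*M_S),\qquad\Psi(\gr M)\cong\gr_F\HH^\bullet(i^!M_S).
\]
\end{lemma}

\begin{proof}
Since $G\times S\to X$ is smooth, restriction to $S$ is exact on equivariant quasi-coherent sheaves. So $\gr M_S$ is the restriction of $\gr M$ twisted by the determinant of the normal bundle of $S$, with $T_S\subset T_X|_S$ acting as before. Hence $\overline{\gr M}$ is the cohomology of the fibre of $\kappa(\gr M_S)$ at $x$. Apply Proposition~\ref{prop:stalk}.
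\end{proof}

\section{Morphisms with support}

Suppose now that $O$ is closed, and put $\Ext^\bullet_O(\sF,\sF')=\Ext^\bullet(\sF,\mathrm{R}\Gamma_O\sF')$. There is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to\Ext^i_O(\sF,\sF')\to\Ext^i_\sC(\sF,\sF')\to\Ext^i_\sC(\sF|_{X\setminus O},\sF'|_{X\setminus O})\to\cdots.
\end{equation}

\begin{proposition}\label{prop:local}
Let $O$ be a closed contractive orbit and let $\sF,\sF'$ be small. There is a convergent spectral sequence
\[
\Hom_L\bigl(\Phi(\sF),\Psi(\sF')\otimes\Sym(\fl^*[-2])\bigr)\Longrightarrow\Ext^\bullet_O(\sF,\sF').
\]
It is natural in $\sF$ and $\sF'$, it respects internal gradings, and its differentials raise the symmetric degree.
\end{proposition}

\begin{proof}
Filter $\mathrm{R}\Gamma_O\sF'$ by the powers of the ideal of $O$. The $k$th graded piece is the equivariant dg-module on $O$ with fibre $\sF'_x\otimes\det N\,[-c]\otimes\Sym^kN$. As in Lemma~\ref{lem:rees}, morphisms out of $\sF$ commute with the colimit over $k$. So $\RHom(\sF,\mathrm{R}\Gamma_O\sF')$ has an exhaustive filtration with graded pieces
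\[
\mathrm{R}\Gamma(H,V\otimes\Sym^kN)=C^\bullet(\fu,V\otimes\Sym^kN)^L,
\]
where $V=\RHom_{\sA_x}(\sF_x,\sF'_x)\otimes\det N\,[-c]$ and $C^\bullet(\fu,-)$ is the Chevalley--Eilenberg complex.

To compute $V$ as a complex of $L$-modules, replace $\sA_x$ by the quasi-isomorphic subalgebra $\Sym(\fh[1])\otimes\Sym N$. The Koszul resolution of the first factor gives a spectral sequence
\[
\Ext^\bullet_{\Sym N}(\sF_x,\sF'_x)\otimes\det N\,[-c]\otimes\Sym(\fh^*[-2])\Longrightarrow\HH^\bullet(V).
\]
Only finitely many symmetric powers of $\fh^*$ contribute to each cohomological degree. Minimal free resolutions over $\Sym N$, which is graded by $\lambda$, compute the Ext group by a complex
\[
\Hom(\overline\sF,\overline{\sF'})\otimes\Sym N
\]
whose differential vanishes modulo $N$.

By Lemma~\ref{lem:window}, the space $\Hom(\overline\sF,\overline{\sF'})\otimes\det N\,[-c]$ has weights $\le0$, and its weight zero part is $\Hom(\Phi(\sF),\Psi(\sF'))$. The spaces $N$ and $\fu^*$ have negative weights, and $\fl^*$ has weight zero. Invariants of $L$ have weight zero. So no term that contains a positive power of $N$ or of $\fu^*$ contributes. This leaves only $k=0$, only degree $0$ of the Chevalley--Eilenberg complex, and only the subalgebra $\Sym\fl^*$ of $\Sym\fh^*$. What remains is the spectral sequence in the statement.
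\end{proof}

\chapter{Perverse sheaves as coherent sheaves on loop spaces}

\section{The equivalence}

Suppose that $G$ has finitely many orbits on $X$. Every coherent equivariant $D$-module is then regular holonomic, and we identify their derived category with $D^b_G(X)$. The simple perverse sheaves are the $\IC(O,\rho)$, where $\rho$ is an irreducible representation of $\pi_0(H)=\pi_0(L)$. Each is a summand of the complexification of the Hodge module $\IC(O,\mathbb{Q}[\pi_0(H)])$, from which it inherits a Hodge filtration.

\begin{theorem}\label{thm:main}
Suppose that $G$ has finitely many orbits on $X$, all of them contractive.
\begin{enumerate}[(i)]
\item For simple equivariant $D$-modules $M$ and $M'$, we have
\[
\Ext^i_\sC(\gr M,\gr M')\cong\gr_F\Ext^i_G(M,M').
\]
\item The small objects of $\Coh^G(\mu^{-1}(0))$ are closed under kernels, cokernels and extensions. They form an abelian category of finite length whose simple objects are the sheaves $\gr\IC(O,\rho)$. A complex is small if and only if its cohomology sheaves are small.
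\item There is a quasi-equivalence of dg-categories $D^b_G(X)\cong\sS(X/G)$ taking $\IC(O,\rho)$ to $\gr\IC(O,\rho)$. It identifies $\Perv_G(X)$ with the abelian category in (ii).
\end{enumerate}
\end{theorem}

The proof rests on two lemmata. Put
\[
P=\bigoplus_O\IC(O,\mathbb{Q}[\pi_0(H)])[-\dim O],
\]
where the local systems have Hodge type $(0,0)$. This complex is pure of weight $0$.

\begin{lemma}\label{lem:flat}
The modules $R^i(P,P)$ are free over $\C[\hbar]$. The Hodge structure $\Ext^i_G(P,P)$ is pure of weight $i$, and its Hodge filtration equals the Rees filtration.
\end{lemma}

\begin{proof}
Consider the graded Hodge structure
\[
\Sigma^\bullet=\bigoplus_O\Bigl(\Hom\bigl(\HH^\bullet i^*(P|_S),\HH^\bullet i^!(P|_S)\bigr)\otimes\HH^\bullet(BL^\circ)\Bigr)^{\pi_0(L)}.
\]
It is finite-dimensional in each degree. Removing closed orbits one at a time shows that $\Ext^\bullet_G(P,P)$ is obtained from $\Sigma^\bullet$ by successive spectral sequences of mixed Hodge structures.

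The complex $P|_S$ is pure of weight $0$, since $S$ is transversal to the orbits. By contraction, its stalk at $x$ is also its cohomology on $S$. The stalk therefore has Hodge-theoretic weights both $\le0$ and $\ge0$, so it is pure. By duality the costalk is pure too. Hence $\Sigma^i$ is pure of weight $i$, and all differentials vanish. Thus $\Ext^i_G(P,P)$ is pure of weight $i$ and has the Hodge numbers of $\Sigma^i$.

On the coherent side, $\gr P$ is small by Theorem~\ref{thm:hodge-small}. We have $\HH^{2p}(BL^\circ)=(\Sym^p\fl^*)^{L^\circ}$, of Hodge type $(p,p)$. By Lemma~\ref{lem:slice}, Proposition~\ref{prop:local} and \eqref{eq:les}, the space $\Ext^\bullet_\sC(\gr P,\gr P)$ is obtained by successive spectral sequences from $\gr_F\Sigma^\bullet$. In particular,
\[
\dim\Ext^i_\sC(\gr P,\gr P)\le\dim\Sigma^i=\dim\Ext^i_G(P,P).
\]
By Lemma~\ref{lem:rees}, equality holds and the $R^i$ are free. So the coherent spectral sequences degenerate as well. It follows that the graded pieces of the Rees filtration have the same dimensions as those of the Hodge filtration. By Lemma~\ref{lem:containment} the two filtrations coincide.
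\end{proof}

\begin{lemma}\label{lem:generate}
The sheaves $\gr\IC(O,\rho)$ generate $\sS$ as a thick subcategory. Their internal shifts generate $\sS^{\gr}$.
\end{lemma}

\begin{proof}
The same argument applies in both cases. Let $\mathscr{T}\subset\sS$ be the thick subcategory they generate. We use induction on the number of orbits. Let $O$ be a closed orbit and put $Q_\rho=\gr\IC(O,\rho)$. By Lemma~\ref{lem:slice}, we have $\Phi(Q_\rho)=\Psi(Q_\rho)=\rho$, in degree $0$.

We first show that every small $\sF$ admits a map $\sF\to\sF'$ such that $\Psi(\sF')=0$ and the cone is an iterated extension of shifts of the $Q_\rho$. Suppose that $\Psi(\sF)\ne0$, and let $m$ be its lowest degree. By Lemma~\ref{lem:window}, the space $\Psi^m(\sF)$ contains some irreducible representation $\rho$ of $\pi_0(L)$. The sheaf $Q_\rho$ is supported over $O$, so the lowest term of the spectral sequence in Proposition~\ref{prop:local} gives
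\[
\Hom(Q_\rho[-m],\sF)\cong\Hom_L(\rho,\Psi^m(\sF)).
\]
This isomorphism is natural among small $\sF$ for which $\Psi(\sF)$ lies in degrees $\ge m$. Let $\varphi$ correspond to an embedding of $\rho$. By naturality, that embedding is $\Psi(\varphi)$ composed with the endomorphism of $\rho$ corresponding to the identity of $Q_\rho[-m]$. So $\Psi(\varphi)$ is injective, and passing to the cone of $\varphi$ lowers $\dim\Psi$. Repeating this step produces $\sF'$.

Let $\sS_0\subset\sS$ be the kernel of $\Psi$. By Proposition~\ref{prop:local} and \eqref{eq:les}, restriction to $X\setminus O$ is fully faithful on $\sS_0$. The image of $\mathscr{T}\cap\sS_0$ is therefore a full triangulated subcategory. By the first step, it contains the restrictions of all the generators. By induction, the restriction of any $\sF'\in\sS_0$ is a summand of an object of this image. Full faithfulness then gives $\sF'\in\mathscr{T}$. The first step now shows that $\mathscr{T}=\sS$.
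\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Lemmata~\ref{lem:rees} and~\ref{lem:flat} by passing to summands of $P$.

By (i), each sheaf $\gr\IC(O,\rho)$ has only scalar endomorphisms, and there are no nonzero maps between different ones. The iterated extensions of such a family of objects in an abelian category are closed under kernels and cokernels. They form an abelian category in which the given objects are the simple ones (Ringel 1976, 1.2). The complexes whose cohomology sheaves are such extensions thus form a thick subcategory of $\sC$. It lies in $\sS$ by Theorem~\ref{thm:hodge-small}, and it equals $\sS$ by Lemma~\ref{lem:generate}. This proves (ii).

Let $\mathfrak{E}$ be a flat model of $\bigoplus_k\RHom_{\sD_\hbar}(P,P\langle k\rangle)$. Its specializations are
\[
\mathfrak{E}_0=\RHom_\sC(\gr P,\gr P),\qquad\mathfrak{E}_1=\RHom_{D^b_G(X)}(P,P).
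\]
The second is defined over $\mathbb{R}$ by the Riemann--Hilbert correspondence. Lemma~\ref{lem:flat} supplies the other hypotheses of Lemma~\ref{lem:formal}, so $\mathfrak{E}_0$ and $\mathfrak{E}_1$ are quasi-isomorphic.

The categories $D^b_G(X)$ and $\sS$ are idempotent complete, and they are generated by $P$ and $\gr P$. So they are the categories of perfect dg-modules over $\mathfrak{E}_1$ and $\mathfrak{E}_0$, and they are quasi-equivalent. The idempotents that split $P$ into shifts of simple objects have Hodge type $(0,0)$. Hence the equivalence takes $\IC(O,\rho)$ to $\gr\IC(O,\rho)$. It therefore matches the iterated extensions of these objects, which proves (iii).
\end{proof}

\begin{remark}
The contraction hypothesis cannot be dropped. For $G=\mathbb{G}_a$ acting on a point, every object is small and $\Ext^\bullet_\sC(\C,\C)$ is infinite-dimensional. However, $D^b_G(\mathrm{pt})$ is the derived category of vector spaces.
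\end{remark}

\section{Applications}

We keep the hypotheses of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:unique}
Let $M$ be a simple equivariant $D$-module. Up to a shift, the Hodge filtration is the only $G$-stable good filtration of $M$ whose associated graded is small.
\end{corollary}

\begin{proof}
Let $F$ be the Hodge filtration and $F'$ another such filtration. Good filtrations are commensurable, so we may shift $F'$ until $F\subset F'$ and the induced map $\gr^FM\to\gr^{F'}M$ is nonzero. Its kernel is small and its source is a simple small sheaf, so it is injective. An element of $F'_p\setminus F_p$ would have a nonzero $F$-symbol in the kernel. Hence $F=F'$.
\end{proof}

\begin{example}
For $K$ acting on $\bG/B$, Beilinson--Bernstein localization turns Theorem~\ref{thm:main} and Corollary~\ref{cor:unique} into the first corollary of the introduction. More generally, let $K\times T$ act on $\bG/[B,B]$, where the torus $T=B/[B,B]$ acts through its $m$th power map. Stabilizers change by finite central extensions and normal spaces do not change, so the orbits are still contractive. The equivariant $D$-modules are now sums of $K$-equivariant twisted $D$-modules on $\bG/B$, with twists in $\frac1mX^*(T)/X^*(T)$. This covers every regular rational infinitesimal character.
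\end{example}

Say that the action is of \textbf{Tate type} if the stalks of $P$ have only Hodge types $(p,p)$. This holds for Schubert stratifications of partial flag varieties, including the thick flag varieties of symmetrizable Kac--Moody groups (Kashiwara and Tanisaki 2002). It therefore holds in cases (i) and (iv) of Example~\ref{ex:contractive}. Let $\mathscr{P}$ be the additive category of finite sums of summands of the objects $P[2k]\in D^b_G(X)$.

\begin{corollary}\label{cor:tate}
If the action is of Tate type, then $\sS^{\gr}$ is equivalent to the bounded homotopy category of $\mathscr{P}$. Moreover, the equivalence of Theorem~\ref{thm:main} can be chosen to commute with restriction to invariant open subsets.
\end{corollary}

\begin{proof}
By the proof of Lemma~\ref{lem:flat}, the space $\Ext^\bullet_G(P,P)$ has only Hodge types $(p,p)$. By Theorem~\ref{thm:main}(i), there are no morphisms of nonzero cohomological degree in $\sC^{\gr}$ between the objects $\gr(P(k)[2k])$, where $(k)$ is the Tate twist. Their morphisms of degree zero are those between the objects $P[2k]$. These objects generate $\sS^{\gr}$ by Lemma~\ref{lem:generate}, which gives the first claim. For the second, use part (ii) of Lemma~\ref{lem:formal} in place of part (i).
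\end{proof}

The homotopy category of $\mathscr{P}$ is the usual graded version of $D^b_G(X)$, as constructed from motives by Soergel, Virk and Wendt (2018). Under Koszul duality, Corollary~\ref{cor:tate} realizes it by small $LG$-equivariant sheaves on $LX$. For $B\times B$ acting on $\bG$, the category $\mathscr{P}$ is that of evenly graded Soergel bimodules.

Finally, let $\bG$ be semisimple. The derived stack $\Higgs_\bG(\PP^1)$ is the cotangent stack of $\Bun_\bG(\PP^1)$. The latter is an increasing union of quasi-compact open substacks $\mathscr{U}_n$, to each of which Corollary~\ref{cor:tate} applies. The restriction functors $\sS(\mathscr{U}_{n+1})\to\sS(\mathscr{U}_n)$ therefore have fully faithful left adjoints. Let $\sS_!(\Higgs_\bG(\PP^1))$ be the union of the categories $\sS(\mathscr{U}_n)$ along these adjoints.

\begin{corollary}
For every connected semisimple group $\bG$ there is a quasi-equivalence
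\[
D^b\Coh\bigl(\Higgs^{\mathrm{ss}}_{\bG^\vee}(\PP^1)\bigr)\cong\sS_!\bigl(\Higgs_\bG(\PP^1)\bigr).
\]
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:tate}, the right-hand side is the category of constructible complexes on $\Bun_\bG(\PP^1)$ that are extended by zero from some $\mathscr{U}_n$. Let the constructible spherical Hecke category act on the extension by zero of the constant sheaf on the locus of trivial bundles. This action is an equivalence between the two categories (Lafforgue 2009). By the derived Satake equivalence, the spherical Hecke category is $D^b\Coh^{\bG^\vee}(0\times_{\operatorname{Lie}\bG^\vee}0)$, where the fibre product is derived (Bezrukavnikov and Finkelberg 2008; Arinkin and Gaitsgory 2015, section~12).

The canonical bundle of $\PP^1$ has negative degree, so every Higgs field preserves the Harder--Narasimhan reduction. A semistable $\bG^\vee$-Higgs bundle is therefore the trivial bundle with zero Higgs field. Since $\mathrm{R}\Gamma(\PP^1,\Omega^1)=\C[-1]$, the derived stack of such Higgs bundles is $(0\times_{\operatorname{Lie}\bG^\vee}0)/\bG^\vee$.
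\end{proof}

\chapter*{References}

\begingroup\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
\item Arinkin, D. and D. Gaitsgory (2015). Singular support of coherent sheaves and the geometric Langlands conjecture. \emph{Selecta Math.} 21.
\item Arkhipov, S. and T. Kanstrup (2015). Equivariant matrix factorizations and Hamiltonian reduction. arXiv:1510.07472.
\item Arkhipov, S. and S. Ørsted (2020). Equivariant sheaves on loop spaces. arXiv:2008.04794.
\item Ben-Zvi, D., H. Chen, D. Helm and D. Nadler (2023). Between coherent and constructible local Langlands correspondences. arXiv:2302.00039.
\item Ben-Zvi, D. and D. Nadler (2012). Loop spaces and connections. \emph{J. Topol.} 5.
\item Bernstein, J. and V. Lunts (1995). Localization for derived categories of $(\fg,K)$-modules. \emph{J. Amer. Math. Soc.} 8.
\item Bezrukavnikov, R. (2016). On two geometric realizations of an affine Hecke algebra. \emph{Publ. Math. IHÉS} 123.
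\item Bezrukavnikov, R. and M. Finkelberg (2008). Equivariant Satake category and Kostant--Whittaker reduction. \emph{Mosc. Math. J.} 8.
\item Chen, H. (2023). Categorical cyclic homology and filtered $\mathcal{D}$-modules on stacks: Koszul duality. arXiv:2301.06949.
\item Davis, D. and K. Vilonen (2023). Unitary representations of real groups and localization theory for Hodge modules. arXiv:2309.13215.
\item Deligne, P., P. Griffiths, J. Morgan and D. Sullivan (1975). Real homotopy theory of Kähler manifolds. \emph{Invent. Math.} 29.
\item Donagi, R. and T. Pantev (2012). Langlands duality for Hitchin systems. \emph{Invent. Math.} 189.
\item Halpern-Leistner, D. (2015). The derived category of a GIT quotient. \emph{J. Amer. Math. Soc.} 28.
\item Halpern-Leistner, D. and D. Pomerleano (2020). Equivariant Hodge theory and noncommutative geometry. \emph{Geom. Topol.} 24.
\item Halpern-Leistner, D. and S. Sam (2020). Combinatorial constructions of derived equivalences. \emph{J. Amer. Math. Soc.} 33.
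\item Kaledin, D. (2007). Some remarks on formality in families. \emph{Mosc. Math. J.} 7.
\item Kashiwara, M. and T. Tanisaki (2002). Parabolic Kazhdan--Lusztig polynomials and Schubert varieties. \emph{J. Algebra} 249.
\item Lafforgue, V. (2009). Quelques calculs reliés à la correspondance de Langlands géométrique pour $\PP^1$. Notes.
\item Mirković, I. and S. Riche (2010). Linear Koszul duality. \emph{Compos. Math.} 146.
\item Pădurariu, T. and Y. Toda (2025). The Dolbeault geometric Langlands conjecture via limit categories. arXiv:2508.19624.
\item Ringel, C. M. (1976). Representations of $K$-species and bimodules. \emph{J. Algebra} 41.
\item Saito, M. (1988). Modules de Hodge polarisables. \emph{Publ. RIMS} 24.
\item Saito, M. (1990). Mixed Hodge modules. \emph{Publ. RIMS} 26.
\item Soergel, W., R. Virk and M. Wendt (2018). Equivariant motives and geometric representation theory. arXiv:1809.05480.
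\item Špenko, Š. and M. Van den Bergh (2017). Non-commutative resolutions of quotient singularities for reductive groups. \emph{Invent. Math.} 210.
\item Tanisaki, T. (1987). Hodge modules, equivariant $K$-theory and Hecke algebras. \emph{Publ. RIMS} 23.
\item Teleman, C. (2000). The quantization conjecture revisited. \emph{Ann. of Math.} 152.
\item Toda, Y. (2026a). A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves. arXiv:2602.09359.
\item Toda, Y. (2026b). The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus. arXiv:2606.28878.
\item Toda, Y. (2026c). Semiorthogonal decompositions of limit categories for symmetric stacks. arXiv:2611.33771.
\item Tubach, S. (2025). Mixed Hodge modules on stacks. \emph{Forum Math. Sigma} 13.
\end{list}
\endgroup

\end{document}
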